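\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Homneg}{\operatorname{Hom}_{\leq 0}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\FS}{\operatorname{FS}}
\newcommand{\HMF}{\operatorname{HMF}}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\Bi}{\operatorname{Bi}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\PP}{\mathcal P}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}

\begin{document}

\title[Exceptional sequences and stability conditions]{From exceptional
sequences to stability conditions via oscillatory integrals}
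\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be an isolated hypersurface singularity. The Morsifications of $f$
give exceptional sequences in its Fukaya--Seidel category, related by
mutations. From these we construct a holomorphic family of Bridgeland
stability conditions over the base of the miniversal unfolding of $f$, whose
central charges are oscillatory integrals. For weighted homogeneous $f$ we
obtain a stability condition on which the Serre functor acts by a rotation.
For a Dynkin quiver $Q$ of type $A$, $D$ or $E$, we show that the space of
stability conditions on $D^b(\Bbbk Q)$ is isomorphic to the unfolding space
of the corresponding simple singularity, as conjectured by Takahashi. We also
obtain Toda's Gepner conjecture for all Fermat polynomials.
\end{abstract}

\maketitle

\section*{Introduction}

The starting point of this paper is the following problem. Let $Q$ be a
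Dynkin quiver with $n$ vertices. Buan, Reiten and Thomas \cite{brt} used
mutations of exceptional sequences in $D^b(\Bbbk Q)$ to pass from silting
objects and $m$-clusters to $\Homneg$-configurations and $m$-noncrossing
partitions. This combinatorics governs two complex manifolds. One is
Bridgeland's space of stability conditions \cite{br1}, which has a cell for
each $\Homneg$-configuration. The other is the space $\CC^n$ of deformations
$F_t$ of the simple singularity of the same type, where exceptional sequences
appear as distinguished bases of vanishing cycles, see \cite{lo,agv}.
Takahashi \cite{ta} conjectured that the two manifolds are the same, the
central charges being the oscillatory integrals
$$Z_t(\Gamma)=\int_\Gamma e^{-F_t(x)}\,dx.$$
This was proved in type $A_2$ in \cite{bqs} and in type $A_n$ in \cite{hkk}.
The latter proof uses flat surfaces, which are not available in type $E$.

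The conjecture is a case of a general prediction of mirror symmetry, see
\cite{ta,br2}. For any isolated hypersurface singularity $f$, the oscillatory
integrals should be the central charges of stability conditions on the
Fukaya--Seidel category $\FS(f)$. If $f$ is weighted homogeneous, then $f$
itself should give a {\em Gepner point}, that is, a stability condition on
which the Serre functor acts by adding a constant to all phases. Gepner
points were constructed in Dynkin type in \cite{kst}. Toda \cite{to}
formulated the conjecture for graded matrix factorizations and proved it in
some cases of small dimension, and the case of quintic threefolds is treated
in \cite{oai}.

Our main result is the construction of these stability conditions for every
isolated hypersurface singularity. It gives a Gepner point for every weighted
homogeneous one. Specializing to simple singularities, we get a uniform proof
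of Takahashi's conjecture in types $A$, $D$ and $E$. As a further application
we prove Toda's conjecture for $y_1^{p_1}+\dots+y_d^{p_d}$, with $d$ and the
$p_j$ arbitrary.

The method is to replace $F_t$ by $RF_t$ with $R$ large. For generic $t$ there
is then a stability condition whose stable objects are just the shifts of the
terms of an exceptional sequence. We continue it by hand over the places
where the sequence mutates, and where two critical values collide. This only
involves exceptional pairs. We then show that the components of any space of
stability conditions are Stein manifolds, so that Hartogs' theorem extends the
family over all remaining values of $t$, including $t=0$. The method does not
describe the stable objects at $t=0$ geometrically.

The paper has the following structure. Section 1 collects background on
exceptional sequences and stability conditions. In Section 2 we introduce the
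categories we work with and state the main theorem. In Section 3 we prove the
Stein property, and in Section 4 we treat gluing and exceptional pairs. The
three parts of the main theorem are proved in Sections 5, 6 and 7. Section 8
deals with matrix factorizations.

Stability conditions were built from exceptional sequences and
semiorthogonal decompositions in \cite{ma,cp}. The idea that central charges
with exponential asymptotics should lead to such glued stability conditions is
central in \cite{hl,hjr}. What we add is a way of passing from the glued
region to the whole unfolding.

\section{Preliminaries on exceptional sequences and stability conditions}

Let $\Bbbk$ be a field. Our triangulated categories are $\Bbbk$-linear and
algebraic, and $\Hom^\bullet(X,Y)=\bigoplus_p\Hom(X,Y[p])$ is always finite
dimensional.

\subsection{Exceptional sequences}

A sequence $\E=(E_1,\dots,E_n)$ in $\D$ is {\em exceptional} if
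$\Hom^\bullet(E_i,E_i)=\Bbbk$ and $\Hom^\bullet(E_j,E_i)=0$ for $j>i$. It is
{\em complete} if it generates $\D$. As in \cite{brt}, the mutation $\mu_i$
replaces $(E_i,E_{i+1})$ by $(E_{i+1},E_i^\ast)$, where $E_i^\ast$ is given by
the triangle
$$E_i^\ast\to E_i\to\bigoplus_p\Hom(E_i,E_{i+1}[p])^\vee\otimes E_{i+1}[p]\to
E_i^\ast[1].$$
The following is from \cite{bo,bk}. For hereditary algebras see also
\cite[Section 3]{brt}.

\begin{proposition}\label{p:exc}
Let $\E$ be a complete exceptional sequence in $\D$.
\begin{itemize}
\item[(a)] The $\mu_i$ define an action of the braid group on complete
exceptional sequences.
\item[(b)] The inclusion of the triangulated subcategory generated by a
subsequence of $\E$ has both adjoints.
\item[(c)] $\D$ has a Serre functor $\nu$, and
$(\mu_{n-1}\cdots\mu_1)^n(\E)=\nu^{-1}(\E)$.
\end{itemize}
\end{proposition}

\subsection{Stability conditions}

Fix a lattice $\Lambda\simeq\ZZ^n$ and a homomorphism $K_0(\D)\to\Lambda$. When
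$\D$ has a complete exceptional sequence, we take this to be an isomorphism.
Give $\Lambda$ the standard Euclidean norm and
$\Hom(\Lambda,\CC)=\CC^n$ the dual Hermitian norm. We write $\|X\|$ for the
norm of the class of an object $X$.

A stability condition $\sigma=(Z,\PP)$ consists of a central charge
$Z\colon\Lambda\to\CC$ and a compatible slicing $\PP$, see \cite{br1}. We
always require the support property, which says that $|Z(E)|/\|E\|$ is bounded
away from zero for $E$ stable. For $X\neq0$ we let $\phi^+(X)$ and
$\phi^-(X)$ be the largest and smallest phases of its Harder--Narasimhan
factors $X_j$, and $m(X)=\sum|Z(X_j)|$ its mass. The distance between two
slicings is the supremum of the differences between the values of
$\phi^\pm$. The topology on the space $\Stab(\D)$ of stability conditions is
that of uniform convergence of $\phi^\pm$ and $\log m$. For $E\in\PP(\phi)$
nonzero, we call $\log|Z(E)|+\pi i\phi$ the {\em logarithmic charge} of $E$.
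For $z\in\CC$, the stability condition $\sigma\cdot z$ is obtained by adding
$z$ to all logarithmic charges. For $W\in\Hom(\Lambda,\CC)$ put
$$\|W\|_\sigma=\sup_{E\text{ stable}}\frac{|W(E)|}{|Z(E)|}
=\sup_{X\ne0}\frac{|W(X)|}{m(X)}.$$

\begin{proposition}\label{p:stab}
Let $\sigma=(Z,\PP)$ be in $\Stab(\D)$.
\begin{itemize}
\item[(a)] The map $\Stab(\D)\to\CC^n$ given by the central charge is a local
homeomorphism. Two stability conditions with the same central charge, whose
slicings have distance less than $1$, are equal.
\item[(b)] If $\|W-Z\|_\sigma<\sin(\pi/20)$, there is a stability condition with
central charge $W$ whose slicing has distance less than $1/20$ from $\PP$.
\item[(c)] Let $q$ be a quadratic form on $\Lambda\otimes\RR$ which is
non-negative on semistable objects and negative definite on $\ker Z$. Let $P$
be the component containing $Z$ of the set of central charges on whose kernel
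$q$ is negative definite. Then an open neighbourhood of $\sigma$ is a covering
space of $P$.
\item[(d)] A stable object remains stable in a neighbourhood of $\sigma$.
\item[(e)] For a triangle $X'\to X\to X''\to X'[1]$ we have
$m(X)\le m(X')+m(X'')$.
\end{itemize}
\end{proposition}

Here (a) and (b) are from \cite{br1}, (c) is from \cite{ba}, (d) from \cite{bm}
and (e) from \cite{ik}. By (a), two continuous families of stability
conditions over a connected space, with the same central charges, are equal
as soon as they agree at one point. Such a family is holomorphic if its
central charge is.

\section{Thimbles and categorifications}

In this section we recall the Picard--Lefschetz theory we need, for which we
refer to \cite{agv}, and connect it with exceptional sequences.

\subsection{Unfoldings and thimbles}\label{ss:unf}

Let $f\colon(\CC^d,0)\to(\CC,0)$ have an isolated critical point with Milnor
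number $n$. Let $\varphi_1=1,\varphi_2,\dots,\varphi_n$ be monomials forming a
basis of the Jacobian algebra, and put $F_t=f+\sum t_i\varphi_i$. Choose a
Milnor ball $\mathbb B\subset\CC^d$, then a small $\eta>0$, and then a small
open ball $M\subset\CC^n$ around $0$. For $t\in M$, the function $F_t$ has $n$
critical points in $\mathbb B$, counted with multiplicity, and we may assume
that the critical values $u_1,\dots,u_n$ satisfy $|u_i|<\eta/4$. The lattice
$$\Lambda=H_d\bigl(\mathbb B\cap\{|F_t|\le\eta\},\ \mathbb B\cap\{F_t=\eta\}\bigr)
\simeq\ZZ^n$$
does not depend on $t$. The set $\widetilde M$ of pairs $(x,t)$ with $x$ a
critical point of $F_t$ is a complex manifold, which is finite over $M$.

Let $\Sigma\subset M$ be the hypersurface where the $u_i$ are not distinct.
Outside $\Sigma$, the $u_i$ are local coordinates. Outside a subset of complex
codimension two in $M$, a point of $\Sigma$ has exactly $n-1$ distinct critical
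values, and these are local coordinates on $\Sigma$. The double value comes
either from two nondegenerate critical points or from one point of type $A_2$.

Let $M_j$ be the open set where there are at least $n-j$ distinct numbers
among the $\Im u_i$. For $t\in M_0$ we number the critical values so that
$$\Im u_1>\dots>\Im u_n.$$
Join $u_i$ to $\eta$ by going horizontally to the line of real part $\eta/2$,
and from there straight to $\eta$. The Lefschetz thimbles over these paths
give a basis $\Gamma_1,\dots,\Gamma_n$ of $\Lambda$, defined up to signs, which
we call the {\em thimbles at $t$}. There is a bilinear form on $\Lambda$, the
Seifert form, such that $\langle\Gamma_i,\Gamma_i\rangle=1$ and
$\langle\Gamma_j,\Gamma_i\rangle=0$ for $j>i$, for all $t\in M_0$. If $u_i$ and
$u_{i+1}$ are the values which collide at a point of $\Sigma\cap M_1$, then
near this point $\langle\Gamma_i,\Gamma_{i+1}\rangle$ is $0$ in the
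nondegenerate case and $\pm1$ in the $A_2$ case.

Fix a holomorphic volume form $\Omega$ near $\mathbb B$. For $R>0$ and
$\Gamma\in\Lambda$, put
$$Z^0_{R,t}(\Gamma)=\int_\Gamma e^{-RF_t}\,\Omega.$$
This is well defined since $\Omega$ restricts to zero on $\{F_t=\eta\}$. We
let $Z_{R,t}$ be either $Z^0_{R,t}$, or any family of homomorphisms
$\Lambda\to\CC$, continuous in $(R,t)$ and holomorphic in $t$, such that
\begin{equation}\label{e:pert}
Z_{R,t}-Z^0_{R,t}=O(e^{-\eta R/2})
\end{equation}
locally uniformly in $t$, as $R\to\infty$.

Let $\Gamma$ be a thimble of a nondegenerate critical point of $F_{t_0}$, over a
path along which the real part increases at a positive rate. Let $u(t)$ be the
corresponding critical value. Laplace's method gives, uniformly for $t$ near
$t_0$,
\begin{equation}\label{e:lap}
Z_{R,t}(\Gamma)=R^{-d/2}e^{-Ru(t)}\bigl(a(t)+O(1/R)\bigr),\qquad
a^2=(2\pi)^d/\operatorname{Hess}.
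\end{equation}
Here $\operatorname{Hess}$ is the Hessian determinant at the critical point,
taken with respect to $\Omega$. We call $a$ the {\em amplitude} of $\Gamma$.

\subsection{Categorifications}

Suppose that $K_0(\D)$ with its Euler form is identified with $\Lambda$ with
its Seifert form, and that we are given a complete exceptional sequence whose
classes are the thimbles at some point of $M_0$. We {\em transport} it along
paths in $M\setminus\Sigma$ as follows. A generic path leaves $M_0$ finitely
many times, and each time two values $u_i,u_{i+1}$ exchange the order of their
imaginary parts. We apply $\mu_i$ if $\Re u_i<\Re u_{i+1}$ at this moment, and
$\mu_i^{-1}$ otherwise. Thus the object belonging to the critical value on the
right is unchanged, and the other one is mutated. By Proposition
\ref{p:exc}(a), the result only depends on the homotopy class of the path. By
the Picard--Lefschetz formula, its classes are again the thimbles.

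We call $\D$, with these data, a {\em categorification} of $f$ if the
following holds.
\begin{itemize}
\item[(C)] If $u_i$ and $u_{i+1}$ collide at $t_0\in\Sigma\cap M_1$, then every
sequence obtained by transport to a point of $M_0$ near $t_0$ satisfies
$\dim\Hom^\bullet(E_i,E_{i+1})\le1$.
\end{itemize}
The Euler form then shows that this dimension is $0$ in the nondegenerate case
and $1$ in the $A_2$ case.

In forming the Fukaya--Seidel category we add squares to $f$ so that $d\ge4$,
and we use the orientation convention for which the thimbles are exceptional
in the order above.

\begin{proposition}\label{p:cat}
\begin{itemize}
\item[(a)] If $f$ is a simple singularity and $Q$ is a Dynkin quiver of the same
type, then $D^b(\Bbbk Q)$ is a categorification of $f$.
\item[(b)] For any $f$, the derived Fukaya--Seidel category $\FS(f)$ is a
categorification of $f$.
\end{itemize}
\end{proposition}

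\begin{proof}
(a) There is a distinguished basis of $\Lambda$ whose diagram is the Dynkin
diagram \cite{agv}. We match it with the simple modules for a suitable
orientation, and obtain a sequence at a point of $M_0$ by mutations. For an
exceptional pair in $D^b(\Bbbk Q)$, the space $\Hom^\bullet(E_i,E_{i+1})$ is
concentrated in one degree \cite[Lemma 1.2]{brt}. Its dimension is therefore
$|\langle\Gamma_i,\Gamma_{i+1}\rangle|$, which gives (C).

(b) We use the following facts from \cite{se1,se2}, see also \cite{ke2}. A
distinguished basis of Lagrangian vanishing cycles $V_i$ gives a complete
exceptional sequence in $\FS(f)$, with
$\Hom^\bullet(E_i,E_j)=HF^\bullet(V_i,V_j)$ for $i<j$, and with the Seifert form
as Euler form. Hurwitz moves correspond to mutations. Moving $t$ in
$M\setminus\Sigma$, and carrying the vanishing paths along, does not change the
Floer groups. Hence the Hom spaces of a transported sequence are the Floer
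groups of the vanishing cycles at the end of the path. Near $t_0$, the cycles
$V_i$ and $V_{i+1}$ come from the Milnor fibres of the critical points of
$F_{t_0}$ with the double value, which embed exactly in that of $f$, see
\cite{ke1}. So up to Hamiltonian isotopy they are either disjoint, or they are
the two standard spheres of type $A_2$, which meet transversally in one point.
\end{proof}

\subsection{Main results}\label{ss:main}

When $f$ is weighted homogeneous, we give it degree $1$, let $q_j>0$ be the
degree of $x_j$, and take $\Omega=dx$. Put
$$|q|=\sum q_j,\qquad \hat c=d-2|q|,\qquad w_i=1-\deg\varphi_i.$$
For $R>0$ write $R\cdot t=(R^{w_i}t_i)$. Let $M^+\subseteq\CC^n$ be the
coordinate subspace given by the $t_i$ with $w_i>0$. For $t\in M^+$ and $\rho$
large, $\rho^{-1}\cdot t$ lies in $M$, and rescaling $x$ turns $\Gamma\in\Lambda$
into a chain with boundary on $\{F_t=\rho\eta\}$. Letting $\rho\to\infty$, we get
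the oscillatory integral over the corresponding noncompact cycle,
$$Z_t(\Gamma)=\int_\Gamma e^{-F_t}dx
=\lim_{\rho\to\infty}\rho^{|q|}Z^0_{\rho,\,\rho^{-1}\cdot t}(\Gamma).$$
For a simple singularity we have $M^+=\CC^n$.

\begin{theorem}\label{t:main}
Let $\D$ be a categorification of $f$, and let $M$ be sufficiently small.
\begin{itemize}
\item[(a)] For each ball $U$ with closure in $M$ there is a continuous family
$\sigma_R(t)\in\Stab(\D)$, defined for $t\in U$ and all large $R$, with central
charge $Z_{R,t}$. For fixed $t\in U\cap M_0$ and large $R$, its stable objects
are the shifts of the terms of the exceptional sequence transported to $t$.
\item[(b)] If $f$ is weighted homogeneous, there is a holomorphic map
$\sigma\colon M^+\to\Stab(\D)$ such that $\sigma(t)$ has central charge $Z_t$.
The slicing of $\sigma(0)$ satisfies $\nu\PP(\phi)=\PP(\phi+\hat c)$.
\item[(c)] If $f$ is simple and $\D=D^b(\Bbbk Q)$, then
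$\sigma\colon\CC^n\to\Stab(\D)$ is an isomorphism of complex manifolds.
\end{itemize}
\end{theorem}

Parts (a), (b) and (c) are proved in Sections \ref{s:lift}, \ref{s:hom} and
\ref{s:dynkin} respectively.

\section{Spaces of stability conditions are Stein}

In this section $\D$ and $\Lambda\ne0$ are arbitrary. We shall use repeatedly
that a continuous function is plurisubharmonic if, near each point, it is
bounded below by a plurisubharmonic function with the same value at that
point.

\begin{theorem}\label{t:stein}
Every connected component of $\Stab(\D)$ is a Stein manifold.
\end{theorem}

\begin{proof}
A component is an unramified domain over $\CC^n$. Let $\delta(\sigma)$ be the
supremum of the radii of the balls around $Z$ which lift to $\Stab(\D)$ through
$\sigma$. By Oka's theorem \cite{oka}, an unramified domain over $\CC^n$ is
Stein if $-\log\delta$ is plurisubharmonic.

For $0<p\le1$ put
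$$c_p(\sigma)=\inf_{X\neq0}\frac{m(X)}{\|X\|^p}
=\inf_{E\text{ stable}}\frac{|Z(E)|}{\|E\|^p}.$$
The two infima agree because $\|\cdot\|^p$ is subadditive. The first shows that
$c_p$ is continuous. Since $\|E\|\ge1$, the functions $c_p$ decrease to
$c_1>0$ as $p$ increases to $1$.

Let $p<1$. Then $|Z(E)|/\|E\|^p\ge c_1\|E\|^{1-p}$, so the infimum is attained
by a stable object $E$. For $\sigma'=(Z',\PP')$ near $\sigma$, the object $E$ is
still stable, and so
\begin{equation}\label{e:cp}
c_p(\sigma')\le|Z'(E)|/\|E\|^p,
\end{equation}
with equality at $\sigma$. Hence $-\log c_p$ is plurisubharmonic. By Dini's
theorem, so is $-\log c_1$. It remains to show that $\delta=c_1$.

The form $q(x)=|Z(x)|^2-c_1(\sigma)^2\|x\|^2$ is non-negative on semistable
objects, and it is negative definite on $\ker Z'$ whenever
$\|Z'-Z\|<c_1(\sigma)$. So $\delta\ge c_1$ by Proposition \ref{p:stab}(c).

Suppose that $\delta(\sigma)>r=c_p(\sigma)$ for some $p<1$. Then the closed ball
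of radius $r$ around $Z$ lifts to a compact subset of $\Stab(\D)$. Among its
points satisfying
$$c_p(\sigma')+\|Z'-Z\|\le r,$$
choose one with $c_p(\sigma')$ minimal. It is an interior point of the ball.
Let $E$ be a stable object attaining $c_p(\sigma')$. We can move $Z'$ a small
distance $\varepsilon$ so that $|Z'(E)|$ drops by $\varepsilon\|E\|$. By
(\ref{e:cp}), applied at $\sigma'$, the value of $c_p$ drops by at least
$\varepsilon\|E\|^{1-p}\ge\varepsilon$. This contradicts minimality. Thus
$\delta\le c_p$ for all $p<1$, and $\delta\le c_1$.
\end{proof}

Let $\Delta\subset\CC$ be a disc, and let $\Delta'$ be the complement in $\Delta$
of a smaller closed concentric disc. Let $V\subset\CC^{n-1}$ be a connected open
set, and $V'\subset V$ a nonempty open subset. We call
$(\Delta'\times V)\cup(\Delta\times V')$ a {\em Hartogs figure} with {\em hull}
$\Delta\times V$.

\begin{corollary}\label{c:hartogs}
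A holomorphic map from a Hartogs figure to $\Stab(\D)$ extends to the hull. If
the map depends continuously on a parameter $R\in[R_0,\infty)$, so does the
extension.
\end{corollary}

\begin{proof}
The image lies in one component, which embeds as a closed submanifold of some
$\CC^N$. The coordinate functions extend by the Cauchy integral in the first
variable. By the identity theorem, the extension satisfies the equations of the
submanifold.
\end{proof}

\section{Gluing and exceptional pairs}

In this section we construct the stability conditions which will be needed over
$M_1$. We say that a stability condition is {\em split} for an exceptional
sequence if its stable objects are exactly the shifts of the terms. It is then
determined by the logarithmic charges of the terms.

\subsection{Gluing}

Divide a complete exceptional sequence $\E$ into consecutive blocks, of which at
most one has length two and the others have length one. Let $\D_1,\dots,\D_r$ be
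the subcategories generated by the blocks. The following is a simple form of the
gluing in \cite{cp,hjr}.

\begin{lemma}\label{l:glue}
There is a number $N$, depending only on $\E$, with the following property. Let
$(Z_j,\PP_j)\in\Stab(\D_j)$ be such that $\phi^-(E_b)>\phi^+(E_a)+N$ whenever
$E_a$ is in an earlier block than $E_b$. Then $Z=\bigoplus Z_j$ and
$\PP(\phi)=\bigoplus\PP_j(\phi)$ define a stability condition on $\D$, which
depends continuously on the given ones.
\end{lemma}

\begin{proof}
We claim that for large $N$ we have
\begin{equation}\label{e:gap}
\Hom(\PP_i(\phi),\PP_j(\psi))=0\qquad\text{for }i\ne j\text{ and }\psi\le\phi+1.
\end{equation}
This is clear for $i>j$. Let $i<j$, and suppose that $\D_i$ is generated by one
object $E_a$. Let $L$ be left adjoint to the inclusion of $\D_j$. If
$Y\in\PP_j(\psi)$ and $\Hom(E_a,Y)=\Hom(LE_a,Y)$ is nonzero, then
$\psi\ge\phi^-(LE_a)$. Since $LE_a$ is a fixed iterated extension of shifts of
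the generators of $\D_j$, we get (\ref{e:gap}). If instead $\D_j$ has one
generator, the argument is dual.

Every object has a filtration whose factors are semistable objects of the
$\D_j$. By (\ref{e:gap}), two adjacent factors from different blocks, whose
phases are not strictly decreasing, form a split extension and can be
interchanged. Sorting gives a Harder--Narasimhan filtration. The remaining
axioms, the support property and continuity are immediate.
\end{proof}

\subsection{A pair with one light object}

Let $(A,B)$ be an exceptional pair generating $\C$, and let $(B,A^\ast)$ be its
mutation. When $B$ has much smaller mass than $A$, its phase can be varied
freely, and this carries one pair to the other.

\begin{lemma}\label{l:light}
There are constants $\rho$ and $C$, and a continuous family
$\sigma(\alpha,\beta)\in\Stab(\C)$ defined for $\Re(\alpha-\beta)>\rho$, with
$Z(A)=e^\alpha$ and $Z(B)=e^\beta$, such that the following hold.
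\begin{itemize}
\item[(a)] $B$ is stable with logarithmic charge $\beta$.
\item[(b)] If $\Im(\beta-\alpha)>C$, then $\sigma(\alpha,\beta)$ is split for
$(A,B)$, and $A$ has logarithmic charge $\alpha$. If $\Im(\beta-\alpha)<-C$, it is
split for $(B,A^\ast)$, and $A^\ast$ has logarithmic charge
$\alpha+O(|e^{\beta-\alpha}|)$.
\item[(c)] We have $m(A)\le C|Z(A)|$, the numbers $\pi\phi^\pm(A)$ are within $C$
of the interval between $\Im\alpha$ and $\Im\beta$, and
$$\|W\|_{\sigma(\alpha,\beta)}\le C\max\bigl(|W(A)/Z(A)|,\,|W(B)/Z(B)|\bigr).$$
\end{itemize}
\end{lemma}

\begin{proof}
For $k\in\ZZ$ define $A_k$ by the triangle
$$A_k\to A\to\bigoplus_{p\le k}\Hom(A,B[p])^\vee\otimes B[p]\to A_k[1].$$
Then $A_k=A$ for $k\ll0$ and $A_k=A^\ast$ for $k\gg0$. The long exact sequences
give $\Hom(A_k,B[p])=0$ for $p\le k$, and $\Hom(B[p],A_k)=0$ for $p\ge k$, and
$\Hom(A_k,A_k[p])\simeq\Hom(A,A[p])$ for $p\le0$. So $A_k$ and $B[k]$ form a
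simple-minded collection, and they are the simple objects of a bounded heart
$\A_k$ of finite length, see \cite{ky}.

Using the action of $\CC$, we may assume that $\alpha=\pi i/2$. Choose $\rho$ so
that $|Z(B)|\dim\Hom^\bullet(A,B)\le1/2$. Then $|Z(A_k)-i|\le1/2$ for all $k$.
Let $\sigma(\alpha,\beta)$ be given by $Z$ and the heart $\A_k$, where
$k+\Im\beta/\pi\in(0,1]$.

We need to check continuity at a point where $B[k+1]$ has phase $1$. There the
heart is $\A_{k+1}$, and $\PP(1)$ consists of the sums of copies of $B[k+1]$. The
octahedral axiom gives a triangle $A_{k+1}\to A_k\to B[k+1]^e\to A_{k+1}[1]$, so
$A_k$ is in $\A_{k+1}$. As $\Hom(B[k+1],A_k)=0$, both $A_k$ and $A_{k+1}$ have
all their phases in the open interval $(0,1)$. Hence the heart of any nearby
stability condition contains $A_k$, $A_{k+1}$ and the appropriate shift of $B$.
It therefore contains, and so equals, the heart prescribed above.

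Now (a) is clear, and (b) holds because $\A_k$ is semisimple for large $|k|$.
The first two assertions of (c) follow from the triangle defining $A_k$. If
$X\in\A_k$ has class $a[A_k]+b[B[k]]$, then $a\le2\Im Z(X)$, and hence
$b|Z(B)|\le|Z(X)|+3a/2\le4|Z(X)|$. This gives the last assertion.
\end{proof}

\subsection{A pair of type $A_2$}

Suppose now that $\Hom^\bullet(A,B)=\Hom(A,B[1])=\Bbbk$. The indecomposable
objects of $\C$ can be listed as $Y_k$, for $k\in\ZZ$, with $Y_1=A$,
$Y_{-1}=B$, $Y_{k+3}=Y_k[1]$ and triangles
$Y_{k-1}\to Y_k\to Y_{k+1}\to Y_{k+2}$.

Let $\omega=e^{2\pi i/3}$. Let $\gamma_0$ be the contour from $\omega^{-1}\infty$
to $\omega\infty$ along two rays through $0$, and let $\gamma_k$ be its rotation
by $\omega^{-k}$, with orientation multiplied by $(-1)^k$. Put
$$z_k(s)=\frac1{2\pi i}\int_{\gamma_k}e^{-\xi^3/3+s\xi}\,d\xi
=e^{\pi ik/3}\Ai(\omega^{-k}s).$$
The following is a form of the result of \cite{bqs}. We give a direct proof,
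since we need the estimates. The properties of the Airy functions which we use
are in \cite{ol}.

\begin{lemma}\label{l:airy}
There is a continuous map $\tau\colon\CC\to\Stab(\C)$, with $Z(Y_k)=z_k(s)$ at
$\tau(s)$, and a constant $C$, such that the following hold.
\begin{itemize}
\item[(a)] For $s\ll0$, the stability condition $\tau(s)$ is split for $(A,B)$,
and $\phi(B)-\phi(A)\to\infty$ as $s\to-\infty$.
\item[(b)] $|\phi^\pm(A)|$ and $|\phi^\pm(B)|$ are at most $C(1+|s|^{3/2})$.
\item[(c)] If $Y_k$ is semistable at $\tau(s)$, then
$|z_k(s)|\ge C^{-1}e^{-|s|^{3/2}}$, and $\gamma_k$ can be deformed inside the
disc $|\xi|\le C(1+|s|^{1/2})$ to a contour $\gamma$ with
$$\int_\gamma|e^{-\xi^3/3+s\xi}|\,|d\xi|\le C|z_k(s)|.$$
\end{itemize}
\end{lemma}

\begin{proof}
We can make $A$ and $B$ stable with any prescribed logarithmic charges, provided
that $\theta=\phi(B)-\phi(A)>-1$. For $|\theta|<1$ we use the heart with simples
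$A$ and $B$, and the action of $\CC$. For $\theta>0$ we use the split stability
condition, which exists since (\ref{e:gap}) holds. The object $Y_0$ is
semistable if and only if $\theta\le0$.

For real $s\ge0$ we have $z_0=\Ai>0$ and $z_{\pm1}=(\Ai\pm i\Bi)/2$ with $\Bi>0$.
So all $z_{k+1}/z_k$ lie in the upper half plane. Since
$z_k(\omega^{-1}s)=e^{-\pi i/3}z_{k+1}(s)$, this is true on all three rays
$\omega^j\RR_{\ge0}$. On their union we define $\tau$ by making all $Y_k$ stable,
with phases which are continuous and equal to $k/3$ at $s=0$.

By symmetry it suffices to extend $\tau$ over the sector
$|\arg(-s)|\le\pi/3$. The zeros of $\Ai$ are negative real numbers, so
$z_1$ and $z_{-1}$ have no zeros in this sector. Thus the logarithmic charges of
$A$ and $B$ extend over it, and $\theta$ is harmonic. On the boundary we have
$-1<\theta<0$. With $\zeta=\frac23(-s)^{3/2}$, the asymptotic formula for $\Ai$
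gives
$$\pi\theta=2\Re\zeta-\pi/2+o(1)$$
uniformly as $s\to\infty$ in the sector. Here the multiple of $2\pi$ is fixed by
the boundary, where $\Re\zeta=0$. Since $\Re\zeta\ge0$, the minimum principle
shows that $\theta>-1$ throughout. This defines $\tau$, and (a) and (b) follow
from the asymptotic formula.

For (c) we may take $k=0$. The set where $Y_0$ is semistable is closed, and
$z_0$ has no zeros on it. By the formula for $\theta$, outside a bounded set it
lies in $|\arg s|\le3\pi/4$. So (c) is clear for bounded $s$, and for large $s$
we know that $|z_0(s)|$ is comparable to $|s^{-1/4}e^{-\frac23s^{3/2}}|$. For
$|s|=1$ and $|\arg s|\le3\pi/4$, we can deform a bounded part of $\gamma_0$ so
that $\Re(-\xi^3/3+s\xi)$ has a unique global maximum on it, which is
nondegenerate and lies at the saddle $\xi=-s^{1/2}$. This is the contour used to
derive the asymptotic formula, and it can be chosen uniformly on this compact
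arc. Scaling it by $|s|^{1/2}$ and applying Laplace's method gives (c).
\end{proof}

\section{From exceptional sequences to stability conditions}\label{s:lift}

In this section we prove part (a) of Theorem \ref{t:main}. We construct the
family on $M_0$, continue it to $M_1$, and then extend it to $M$.

An {\em asymptotic lift} on an open subset of $M$ is given locally by
continuous families $\sigma_R(t)$ with central charge $Z_{R,t}$, defined for $t$
in a small open set and $R$ larger than a bound depending on this set. Two
such families are identified near a point if they agree near it for all large
$R$. Asymptotic lifts form a sheaf. Two asymptotic lifts on a connected open set
are equal if they agree near one point. By compactness, an asymptotic lift is
represented by a single family near any compact subset of its domain. So our
task is to construct an asymptotic lift on $M$.

\subsection{Marked sequences}

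A {\em marked sequence} at $t\in M_0$ is an exceptional sequence obtained by
transport to $t$, together with a logarithm $\ell_i$ of the amplitude of $[E_i]$
for each $i$. We identify $(E_i,\ell_i)$ with $(E_i[1],\ell_i+\pi i)$. Marked
sequences are transported by mutating the objects, and by continuing each
$\ell_i$ analytically with its critical point.

By (\ref{e:lap}), a marked sequence determines logarithms
\begin{equation}\label{e:log}
\log Z_{R,t}(E_i)=-Ru_i-\tfrac d2\log R+\ell_i+O(1/R).
\end{equation}
Their imaginary parts increase with $i$, and the gaps tend to infinity with $R$.
By Lemma \ref{l:glue}, they are the logarithmic charges of a split stability
condition. We call the resulting asymptotic lift near $t$ the {\em standard
lift} of the marked sequence. The marked sequence can be recovered from it.

\begin{lemma}\label{l:wall}
The standard lift of a marked sequence can be continued along any generic path
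in $M\setminus\Sigma$, and the result is the standard lift of the transported
marked sequence.
\end{lemma}

\begin{proof}
Consider one crossing, at a point $t_0\in M_1\setminus\Sigma$. Reversing the path
if necessary, we may assume that $\Re u_i<\Re u_{i+1}$ at $t_0$. Let $\E$ be the
sequence before the crossing, and put $(A,B)=(E_i,E_{i+1})$. Bending the path
from $u_i$ slightly above $u_{i+1}$, we see that (\ref{e:log}) holds for $\E$ in a
full neighbourhood of $t_0$. Let $\alpha$ and $\beta$ be the logarithms for $A$
and $B$. Then $\Re(\alpha-\beta)$ grows linearly with $R$, so Lemma
\ref{l:light} gives a stability condition on the block $(A,B)$.

The other critical values have imaginary parts which are distinct and different
from $\Im u_i(t_0)$. By Lemma \ref{l:light}(c) and Lemma \ref{l:glue}, we can
glue to get an asymptotic lift near $t_0$. Lemma \ref{l:light}(b) shows that it is
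the required standard lift on each side.
\end{proof}

\begin{lemma}\label{l:collide}
Let $t_0\in\Sigma\cap M_1$, and let $\E$ be obtained by transport to a point of
$M_0$ near $t_0$. Let $U$ be a sufficiently small ball around $t_0$.
\begin{itemize}
\item[(a)] Some marking of $\E$ is invariant under transport along loops in
$U\setminus\Sigma$.
\item[(b)] The standard lift of every such marking extends to $U$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $u_i$ and $u_{i+1}$ be the colliding values, and let $\C$ be generated by
$E_i$ and $E_{i+1}$. Transport inside $U$ only mutates this pair.

If the critical points are nondegenerate, the pair is orthogonal by (C), and
mutation just interchanges its terms. The $\ell_j$ are single valued on $U$, so
every marking is invariant. Formula (\ref{e:log}) holds on $U$, and split
stability conditions on $\C$ exist for all logarithmic charges. So Lemma
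\ref{l:glue} gives the extension.

Now consider the $A_2$ case. Near the degenerate critical point there are
coordinates $(x,y)\in\CC\times\CC^{d-1}$, depending holomorphically on $t$, such
that
$$F_t=v(t)+x^3/3-s(t)x+y_1^2+\dots+y_{d-1}^2.$$
Here $s(t_0)=0$ and $ds\ne0$, see \cite{agv,cfu}. For small $r>0$ and $t$ near
$t_0$, the boundary of the chain
$$(\gamma_k\cap\{|x|\le r\})\times\{y\in\RR^{d-1}\mid|y|\le r\}$$
lies in $\Re(F_t-v(t))\ge r^3/4$. We prolong the chain inside this region, over
the path from $v(t_0)$ to $\eta$, and get a class $\Gamma^{(k)}\in\Lambda$.

We may transport $\E$ to a point where $s(t)<0$. There
$u_i,u_{i+1}=v\pm\frac23i|s|^{3/2}$, and their thimbles are $\Gamma^{(1)}$ and
$\Gamma^{(-1)}$. Let $A$ be a shift of $E_i$ with class $\Gamma^{(1)}$. By (C)
there is a shift $B$ of $E_{i+1}$ with $\Hom^\bullet(A,B)=\Hom(A,B[1])=\Bbbk$. The
class $\Gamma^{(0)}=\Gamma^{(1)}+\Gamma^{(-1)}$ is a thimble for other values of
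$\arg s$, so $\langle\Gamma^{(0)},\Gamma^{(0)}\rangle=1$. Hence
$\langle\Gamma^{(1)},\Gamma^{(-1)}\rangle=-1$, which forces $[B]=\Gamma^{(-1)}$.
Thus $[Y_k]=\Gamma^{(k)}$ for all $k$.

Integrate over $y$, and substitute $x=R^{-1/3}\xi$ and $S=R^{2/3}s(t)$. This gives
$$\frac{Z_{R,t}(Y_k)}{\kappa}=\frac1{2\pi i}
\int_{\gamma_k\cap\{|\xi|\le rR^{1/3}\}}b_{R,t}(R^{-1/3}\xi)\,
e^{-\xi^3/3+S\xi}\,d\xi+O(e^{-Rr^3/5}),$$
where $\kappa$ is a nonzero constant times $R^{-1/3-(d-1)/2}e^{-Rv(t)}$. The
function $b_{R,t}(x)$ is the normalized Gaussian average over $y$ of the
coefficient of $\Omega$, and it is holomorphic for $|x|\le r$. Given
$\varepsilon>0$, we can choose $r$, and then $U$, so that
$|b_{R,t}-1|\le\varepsilon$ for large $R$. We also arrange that
$|s(t)|^{3/2}<r^3/10$ and $C|s(t)|^{1/2}<r/2$ on $U$.

Suppose that $Y_k$ is semistable at $\tau(S)$. We replace $\gamma_k$ by the
contour in Lemma \ref{l:airy}(c). The part of the integral $z_k(S)$ over
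$|\xi|\ge rR^{1/3}$ is $O(e^{-Rr^3/5})$, while $|z_k(S)|\ge C^{-1}e^{-Rr^3/10}$.
So for large $R$, uniformly on $U$, we have
$$|Z_{R,t}(Y_k)/\kappa-z_k(S)|\le C\varepsilon\,|z_k(S)|.$$
For small $\varepsilon$, Proposition \ref{p:stab}(a) and (b) give a unique
stability condition on $\C$ with central charge $Z_{R,t}$ whose slicing is within
$1/20$ of that of $\tau(S)\cdot\log\kappa$. By uniqueness it is continuous in
$(R,t)$. By Lemma \ref{l:airy}(b), the phases of $A$ and $B$ are
$-R\Im v(t)/\pi+O(1+R|s(t)|^{3/2})$. So after shrinking $U$ we can glue with the
other terms of $\E$, marked in any way, and we get an asymptotic lift on $U$.

Where $s(t)<0$, Lemma \ref{l:airy}(a) and the same uniqueness show that this lift
is split for large $R$. It is therefore the standard lift of a marking of $\E$.
Since the lift is single valued, this marking is invariant by Lemma
\ref{l:wall}, which proves (a). Any other marking is obtained by adding numbers
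$2\pi ik_j$ to the $\ell_j$, with $k_j\in\ZZ$. A loop around $\Sigma$
interchanges the two colliding critical points, so an invariant marking has
$k_i=k_{i+1}$. Acting by $2\pi ik_j$ on each block before gluing, we get (b).
\end{proof}

\begin{proposition}\label{p:M1}
If $M$ is sufficiently small, there is a marked sequence which is invariant under
all loops in $M\setminus\Sigma$. Its standard lift extends to $M_1$.
\end{proposition}

\begin{proof}
Since $M$ is simply connected, $\pi_1(M\setminus\Sigma)$ is generated by
conjugates of small loops around points of $\Sigma\cap M_1$. By Lemma
\ref{l:collide}(a), the transported sequences are therefore independent of the
path, up to shifts of their terms.

The possible pairs $(E_i,\ell_i)$ belonging to one critical point form a
$\ZZ$-torsor, where $1$ acts by adding $2\pi i$ to $\ell_i$. The transport of
this pair does not depend on the pairs chosen for the other critical points. So
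we get a local system of $\ZZ$-torsors on the complement $\widetilde M^\circ$ of
the preimage of $\Sigma$ in $\widetilde M$. Its monodromy is a homomorphism
$H_1(\widetilde M^\circ)\to\ZZ$. By Lemma \ref{l:collide}(a), this vanishes on the
meridians of all components of the removed hypersurface. As $\widetilde M$ is
smooth, it factors through $H_1(\widetilde M)$.

There is only one point of $\widetilde M$ over $0$. So the preimage of a smaller
ball lies in a contractible subset of $\widetilde M$, and over this ball the
local system has a section. This is an invariant marked sequence. The last
assertion follows from Lemmas \ref{l:wall} and \ref{l:collide}(b).
\end{proof}

\subsection{Extension to the whole unfolding}

\begin{proposition}\label{p:extend}
Every asymptotic lift on $M_1$ extends to $M$.
\end{proposition}

\begin{proof}
An asymptotic lift on a Hartogs figure extends to the hull. To see this, apply
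Corollary \ref{c:hartogs} to slightly smaller figures. The extension has central
charge $Z_{R,t}$ by the identity theorem. Now let $N$ be a closed subset of an
open set $U\subseteq M$, and assume that $N$ is a countable union of real
submanifolds of codimension at least two. Then $N$ is nowhere dense and does not
disconnect any connected open set. So an asymptotic lift on $U\setminus N$
extends to $U$, provided that each point of $N$ lies in the hull, contained in
$U$, of a Hartogs figure which avoids $N$. We apply this twice.

First let $p$ be in $M_2\setminus\Sigma$ but not in $M_1$. The $u_i$ are
coordinates near $p$, so there are coordinates centred at $p$ in which the
complement of $M_1$ is $\{\Im z_1=\Im z_2=0\}$. Replace $z_2$ by
$w=-iz_2-z_1^2$. The complement of $M_1$ becomes
$$\{z_1\in\RR,\ \Re w=-z_1^2\}.$$
For small $r$, it does not meet the Hartogs figure
$$\{r/2<|z_1|<r,\ |w|<r^2/4\}\ \cup\ \{|z_1|<r,\ |w|<r^2/4,\ \Re w>0\},$$
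where the other coordinates range over a small ball. The hull contains $p$. Hence
the lift extends to $M'=M_1\cup(M_2\setminus\Sigma)$.

Next let $N=M\setminus M'$ and $p\in N$. By Section \ref{ss:unf}, the closed set
$N$ is a countable union of submanifolds of real dimension at most $2n-3$. The
complex lines through $p$ form a manifold of real dimension $2n-2$, so one of them
meets $N$ only in $p$. Take it as the first coordinate axis. We can then choose a
neighbourhood $\Delta\times V$ of $p$, with closure in $M$, such that
$\Delta'\times V$ avoids $N$. The projection of
$N\cap(\overline\Delta\times V)$ to $V$ is closed and has measure zero. Taking
$V'$ to be its complement, we get the required figure.
\end{proof}

Propositions \ref{p:M1} and \ref{p:extend} together prove part (a) of Theorem
\ref{t:main}. From now on we fix the invariant marked sequence, and let
$\sigma_R(t)$ be the resulting asymptotic lift.

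\section{Specializing to weighted homogeneous singularities}\label{s:hom}

In this section we prove part (b) of Theorem \ref{t:main}, with the notation of
Section \ref{ss:main}.

For $t\in M^+$ and $\rho$ large, $\rho^{|q|}Z^0_{\rho,\rho^{-1}\cdot t}(\Gamma)$
is the integral of $e^{-F_t}dx$ over a chain with boundary on
$\{F_t=\rho\eta\}$. Its derivative with respect to $\rho$ is
$\eta\,e^{-\rho\eta}\rho^{|q|-1}I(\rho^{-1}\cdot t)$, where $I(t')$ is the period
of $dx/dF_{t'}$ over $\partial\Gamma\subset\{F_{t'}=\eta\}$. The function $I$ is
holomorphic on $M$. Integrating from $R$ to $\infty$, we find
$$R^{-|q|}Z_{R\cdot t}-Z^0_{R,t}=O(e^{-\eta R/2})$$
locally uniformly for $t\in M^+\cap M$. Let $t\mapsto t^+$ be the coordinate
projection to $M^+$. In view of (\ref{e:pert}), we may take
$$Z_{R,t}=Z^0_{R,t}+\bigl(R^{-|q|}Z_{R\cdot t^+}-Z^0_{R,t^+}\bigr).$$
For $t$ in a bounded subset of $M^+$ and $R$ large, put
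\begin{equation}\label{e:sigma}
\sigma(t)=\sigma_R(R^{-1}\cdot t)\cdot(|q|\log R).
\end{equation}
The right hand side is continuous in $R$ and has central charge $Z_t$, so it does
not depend on $R$. This defines the holomorphic map
$\sigma\colon M^+\to\Stab(\D)$.

Let $g$ be a diagonal unitary matrix which preserves $f$. It acts on $M$ by the
rule $F_{gt}(gx)=F_t(x)$, and also on $\Lambda$. The points $t$ and $gt$ have the
same critical values.

\begin{lemma}\label{l:sym}
Let $\Phi$ be an autoequivalence of $\D$, and let $\lambda\in\RR$. Suppose that
for some $t\in M_0$ the marked sequences at $t$ and $gt$ are $(E_i,\ell_i)$ and
$(\Phi E_i,\ell_i-\pi i\lambda)$. Then the slicing of $\sigma(0)$ satisfies
$\Phi\PP(\phi)=\PP(\phi-\lambda)$.
\end{lemma}

\begin{proof}
We have $[\Phi E_i]=\pm g[E_i]$, and a change of variables gives
$Z_{R,gt'}(g\Gamma)=\det(g)Z_{R,t'}(\Gamma)$ for all $t'$. So $Z_{R,gt'}(\Phi E_i)$
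is a constant multiple of $Z_{R,t'}(E_i)$, and by (\ref{e:log}) the constant is
$e^{-\pi i\lambda}$. Hence $\Phi^{-1}\sigma_R(gt')\cdot(\pi i\lambda)$ is an
asymptotic lift on $M$. Near $t$ it is the standard lift, so it equals
$\sigma_R(t')$ everywhere. Now take $t'=0$.
\end{proof}

Let $t\in M_0$, and consider the path $(e^{iw_j\theta}t_j)$ for
$0\le\theta\le2\pi$. It ends at $gt$, where
$g=\operatorname{diag}(e^{2\pi iq_j})$. Along it, all critical values are
multiplied by $e^{i\theta}$. So they trace out the full twist
$(\mu_{n-1}\cdots\mu_1)^n$, which acts as $\nu^{-1}$ by Proposition
\ref{p:exc}(c). The Hessian has degree $\hat c$, so each $\ell_i$ changes by
$-\pi i\hat c$. Lemma \ref{l:sym} gives $\nu^{-1}\PP(\phi)=\PP(\phi-\hat c)$. This
proves part (b) of Theorem \ref{t:main}.

\section{The Dynkin case}\label{s:dynkin}

In this section $f$ is simple and $\D=D^b(\Bbbk Q)$, and we prove part (c) of
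Theorem \ref{t:main}. We need two known results. All critical values of $F_t$ are
zero only if $t=0$, see \cite{lo}. The space $\Stab(\D)$ is contractible, see
\cite{qw}.

We have $Z_{R,t}=R^{-|q|}Z_{R\cdot t}$ on $M$. We shall estimate $\sigma_R(t)$ on
compact subsets of $M_1\setminus\Sigma$. Such a set is covered by finitely many
open sets, on each of which $\sigma_R(t)$ is glued from a fixed sequence $\E$, as
in the proof of Lemma \ref{l:wall}. There we can use Lemma \ref{l:light}(c), and
(\ref{e:log}) with Cauchy's estimates gives
\begin{equation}\label{e:der}
d\log Z_{R,t}(E_i)=-R\,du_i+O(1),
\end{equation}
where $d$ refers to $t$. The next lemma transfers such estimates to other points.

\begin{lemma}\label{l:max}
\begin{itemize}
\item[(a)] Let $U\subset M$ be a ball with centre $p$. There are a neighbourhood
$U'$ of $p$ and a compact set $K\subset U\cap(M_1\setminus\Sigma)$ such that
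$\sup_{U'}\psi\le\max_K\psi$ for all plurisubharmonic functions $\psi$ on $U$.
\item[(b)] For a holomorphic family in $\Stab(\D)$ and $X\neq0$, the functions
$\phi^+(X)$, $-\phi^-(X)$, $\log m(X)$ and
$\log\|\partial Z/\partial t_j\|_\sigma$ are plurisubharmonic.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The complement of $M_1\setminus\Sigma$ has real codimension at least two. So
for almost all small $w$, it does not meet the circle $\{p+e^{i\theta}w\}$. Let $K$
be a small compact neighbourhood of this circle, and apply the maximum principle to
the translates of the disc it bounds.

(b) All four functions are continuous. Fix a point. There is a stable object $E$
of phase $\phi^+(X)$ with $\Hom(E,X)\neq0$, and nearby we have
$\phi^+(X)\ge\phi(E)$. The case of $\phi^-$ is dual. If $X_j$ are the
Harder--Narasimhan factors of $X$, their ranges of phases remain disjoint nearby,
so $m(X)=\sum m(X_j)\ge\sum|Z(X_j)|$. Finally, there are finitely many
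indecomposable objects up to shift. So the supremum defining the last function is
attained by a stable object, which remains stable nearby. In each case we have a
plurisubharmonic lower bound with equality at the given point.
\end{proof}

\begin{lemma}\label{l:det}
The function $h(t)=e^{\sum u_i}\det(\partial Z_t/\partial t)$ on $\CC^n$ is a
nonzero constant. In particular, $\sigma$ is a local isomorphism.
\end{lemma}

\begin{proof}
The function $h$ is entire. By (\ref{e:lap}) and (\ref{e:der}), on compact subsets
of $M_1\setminus\Sigma$ we have
$$h(R\cdot t)=\pm R^{\,n|q|-nd/2+n-\sum w_i}
\Bigl(\det(\partial u/\partial t)\prod a_i+O(1/R)\Bigr),$$
where the $a_i$ are the amplitudes. The degrees of the $\varphi_i$ are symmetric
about $\hat c/2$, so $\sum w_i=n-n\hat c/2$, and the exponent of $R$ is zero. By
Lemma \ref{l:max}(a), $h(R\cdot t)$ is bounded for $t$ near $0$, uniformly for
large $R$. Since all $w_i$ are positive, $h$ is bounded on $\CC^n$, and hence
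constant. The displayed formula shows that it is nonzero.
\end{proof}

Adding $z$ to $t_1$ multiplies $Z_t$ by $e^{-z}$, and so replaces $\sigma(t)$ by
$\sigma(t)\cdot(-z)$. Thus $\sigma$ induces a map
$\overline\sigma\colon\CC^n/\CC\to\Stab(\D)/\CC$. We identify $\CC^n/\CC$ with the
hypersurface $\sum u_i=0$.

\begin{proposition}\label{p:proper}
The map $\overline\sigma$ is proper.
\end{proposition}

\begin{proof}
Otherwise there is a sequence tending to infinity whose image converges. Write it
as $R_k\cdot p_k$, with $R_k\to\infty$ and $p_k$ on a small sphere in $M$. We may
assume that $p_k\to p$. By (\ref{e:sigma}), the stability conditions
$\sigma_{R_k}(p_k)$ converge modulo $\CC$. The critical values at $p$ have sum
zero and are not all zero. Let $\varepsilon>0$ be small, and let $U$ be a ball
around $p$ on which the critical values stay within $\varepsilon$ of those at $p$.
Take $K$ as in Lemma \ref{l:max}(a).

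Suppose first that the $\Im u_i(p)$ are not all equal, and let $y^+$ and $y^-$ be
the largest and the smallest. Inside $U$, critical values with imaginary part near
$y^+$ only cross each other. So the subcategory generated by their objects is the
same at all points of $U\cap M_0$. Choose $X\neq0$ in it, and choose $Y\ne0$ in
the same way for $y^-$. By (\ref{e:log}) and Lemma \ref{l:light}(c), on $K$ we
have
$$\pi\bigl(\phi^+(X)-\phi^-(Y)\bigr)\le-R(y^+-y^--2\varepsilon)+O(1).$$
By Lemma \ref{l:max}, this also holds at $p_k$ for large $k$. But the left hand
side is a continuous function on $\Stab(\D)/\CC$, so we have a contradiction.

Otherwise $r=\max\Re u_i(p)$ is positive. Consider the critical values with real
part near $r$. When one of them crosses a value outside this group, it is the one
on the right, and its object is unchanged. So again their objects generate a fixed
subcategory, and we choose $X\neq0$ in it. By Proposition \ref{p:stab}(e), Lemma
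\ref{l:light}(c), (\ref{e:log}) and (\ref{e:der}), on $K$ we have
$$m(X)=O(e^{-R(r-\varepsilon)})\qquad\text{and}\qquad
\|\partial Z_{R,t}/\partial t_j\|_{\sigma_R(t)}=O(R).$$
By Lemma \ref{l:max}, these estimates hold at $p_k$. Let $G$ be a simple module.
The ratio $m(G)/m(X)$ is a continuous function on $\Stab(\D)/\CC$, so it is bounded
along our sequence. Therefore
$$|\partial Z_{R,t}(G)/\partial t_j|\le
\|\partial Z_{R,t}/\partial t_j\|_{\sigma_R(t)}\,m(G)=O(Re^{-R(r-\varepsilon)})$$
at $(R_k,p_k)$, and $\det(\partial Z_{R,t}/\partial t)$ decays exponentially along
the sequence. But by Lemma \ref{l:det} this determinant is a nonzero constant
times a power of $R_k$, since $\sum u_i(p_k)=0$. This is again a contradiction.
\end{proof}

By Lemma \ref{l:det} and Proposition \ref{p:proper}, the map $\overline\sigma$ is
a covering. Its source is connected and its target is contractible, so it is
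bijective. Hence so is $\sigma$, and this proves part (c) of Theorem
\ref{t:main}.

In particular, the Frobenius structure on the unfolding space \cite{sa} can be
carried over to $\Stab(\D)$. In the other direction, the combinatorics of
\cite{brt} describes the global behaviour of the oscillatory integrals. Let
$\mathbb H=\{re^{\pi i\phi}\mid r>0,\ 0<\phi\le1\}$.

\begin{corollary}
The unfolding space $\CC^n$ is the disjoint union of cells indexed by the
$\Homneg$-configurations $X_1\oplus\dots\oplus X_n$ in $D^b(\Bbbk Q)$, or
equivalently by the silting objects, such that
$t\mapsto(Z_t(X_1),\dots,Z_t(X_n))$ maps the corresponding cell homeomorphically
onto $\mathbb H^n$.
\end{corollary}

\begin{proof}
Every bounded heart in $D^b(\Bbbk Q)$ has finite length, and its simple objects
form a $\Homneg$-configuration. This is a bijection, see \cite{ky,brt}. The
stability conditions with a given heart are parametrized by the central charges of
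its simple objects, which are arbitrary elements of $\mathbb H$.
\end{proof}

\section{The link with graded matrix factorizations}

In this section we take $\Bbbk=\CC$. Let $W=y_1^{p_1}+\dots+y_d^{p_d}$ with
$p_j\ge2$. Let $e$ be the least common multiple of the $p_j$, and give $y_j$
degree $e/p_j$. Let $\HMF^\ZZ(W)$ be the homotopy category of graded matrix
factorizations of $W$, with grading shift $(1)$. Toda's central charge $Z_G(X)$ is
the supertrace of $e^{2\pi i/e}$ on the generators of $X$. It satisfies
$Z_G(X(1))=e^{2\pi i/e}Z_G(X)$. The following is the conjecture of \cite{to} for
$W$.

\begin{theorem}
There is a stability condition $(Z_G,\PP)$ on $\HMF^\ZZ(W)$ such that
$\PP(\phi)(1)=\PP(\phi+2/e)$.
\end{theorem}

\begin{proof}
Let $L$ be the abelian group with generators $\vec y_j$ and relations
$p_1\vec y_1=\dots=p_d\vec y_d$. Let $f=\sum x_j^{p_j}$, with squares added if
necessary. Futaki and Ueda \cite{fu} construct equivalences
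$$\FS(f)\simeq D^b(\Bbbk A_{p_1-1}\otimes\dots\otimes\Bbbk A_{p_d-1})
\simeq\HMF^L(W).$$
The first takes the thimbles of a Morsification $\sum g_j(x_j)$ to the tensor
products $E^1_{i_1}\otimes\dots\otimes E^d_{i_d}$, where $(E^j_i)_i$ is the
exceptional sequence of $g_j$. Under the second, the shift $(\vec y_j)$ corresponds
to $\nu_j^{-1}[1]$, where $\nu_j$ is the Serre functor of the $j$-th factor.

This description of the thimbles is preserved by transport along a generic path of
Morsifications of the form $\sum g_j(x_j)$. Indeed, there are two kinds of
crossings. A crossing for one $g_j$ performs the corresponding mutation in the
$j$-th factor, for all values of the other indices. At any other crossing, each of
the two multi-indices involved is larger than the other in some position. The two
objects are then orthogonal by the K\"unneth formula, and are just interchanged.

Now rotate only $g_j$, as at the end of Section \ref{s:hom}. This applies
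$\nu_j^{-1}$ to the objects, and changes each $\ell_i$ by $-\pi i(1-2/p_j)$. By
Lemma \ref{l:sym}, the stability condition $\sigma(0)=(Z,\PP^L)$ on $\HMF^L(W)$
satisfies
$$\PP^L(\phi)(\vec y_j)=\PP^L(\phi+2/p_j),\qquad
Z(X(\vec y_j))=e^{2\pi i/p_j}Z(X),$$
where the second equality comes from the proof of that lemma. The group
$K_0(\HMF^L(W))$ is generated by the grading shifts of the stabilized residue
field, on which $Z_G$ is nonzero. So after acting by $\CC$ we may assume that
$Z=Z_G\circ\pi$, where $\pi\colon\HMF^L(W)\to\HMF^\ZZ(W)$ coarsens the grading.

The degree map $L\to\ZZ$ is onto, and its kernel $H$ is a finite group which fixes
$\sigma(0)$. The category $\HMF^\ZZ(W)$ is the category of $H$-equivariant objects
in $\HMF^L(W)$. The forgetful functor $\iota$ is adjoint to $\pi$, and
$Z(\iota X)=|H|\,Z_G(X)$. A stability condition fixed by a finite group induces one
on the equivariant category \cite{po,mms}, with central charge $Z\circ\iota$ and
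slicing $\PP(\phi)=\{X\mid\iota X\in\PP^L(\phi)\}$. It has the support property
with respect to $\iota\colon K_0(\HMF^\ZZ(W))\to\Lambda$. Finally, $\iota$
intertwines $(1)$ with the shift by an element of $L$ of degree $1$, which adds
$2/e$ to all phases. Dividing the central charge by $|H|$ completes the proof.
\end{proof}

\begin{thebibliography}{MMS}

\bibitem[AGV]{agv} V. I. Arnold, S. M. Gusein-Zade, A. N. Varchenko,
\emph{Singularities of differentiable maps I, II}, Birkh\"auser, 1985 and 1988.

\bibitem[Ba]{ba} A. Bayer, \emph{A short proof of the deformation property of
Bridgeland stability conditions}, Math. Ann. 375 (2019).

\bibitem[BM]{bm} A. Bayer, E. Macr\`i, \emph{The space of stability conditions on
the local projective plane}, Duke Math. J. 160 (2011).

\bibitem[Bo]{bo} A. Bondal, \emph{Representations of associative algebras and
coherent sheaves}, Math. USSR-Izv. 34 (1990).

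\bibitem[BK]{bk} A. Bondal, M. Kapranov, \emph{Representable functors, Serre
functors, and mutations}, Math. USSR-Izv. 35 (1990).

\bibitem[Br1]{br1} T. Bridgeland, \emph{Stability conditions on triangulated
categories}, Ann. of Math. 166 (2007).

\bibitem[Br2]{br2} T. Bridgeland, \emph{Spaces of stability conditions}, Proc.
Sympos. Pure Math. 80 (2009).

\bibitem[BQS]{bqs} T. Bridgeland, Y. Qiu, T. Sutherland, \emph{Stability
conditions and the $A_2$ quiver}, Adv. Math. 365 (2020).

\bibitem[BRT]{brt} A. B. Buan, I. Reiten, H. Thomas, \emph{From $m$-clusters to
$m$-noncrossing partitions via exceptional sequences}, Math. Z. 271 (2012).

\bibitem[CFU]{cfu} C. Chester, B. Friedman, F. Ursell, \emph{An extension of the
method of steepest descents}, Proc. Cambridge Philos. Soc. 53 (1957).

\bibitem[CP]{cp} J. Collins, A. Polishchuk, \emph{Gluing stability conditions},
Adv. Theor. Math. Phys. 14 (2010).

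\bibitem[FU]{fu} M. Futaki, K. Ueda, \emph{Homological mirror symmetry for
Brieskorn--Pham singularities}, Selecta Math. 17 (2011).

\bibitem[HKK]{hkk} F. Haiden, L. Katzarkov, M. Kontsevich, \emph{Flat surfaces and
stability structures}, Publ. Math. IH\'ES 126 (2017).

\bibitem[HL]{hl} D. Halpern-Leistner, \emph{The noncommutative minimal model
program}, arXiv:2301.13168.

\bibitem[HJR]{hjr} D. Halpern-Leistner, J. Jiang, A. Robotis,
\emph{Quasi-convergence of stability conditions}, arXiv:2401.00600.

\bibitem[Ik]{ik} A. Ikeda, \emph{Mass growth of objects and categorical entropy},
Nagoya Math. J. 244 (2021).

\bibitem[KST]{kst} H. Kajiura, K. Saito, A. Takahashi, \emph{Matrix factorizations
and representations of quivers II: type ADE case}, Adv. Math. 211 (2007).

\bibitem[Ke1]{ke1} A. Keating, \emph{Dehn twists and free subgroups of symplectic
mapping class groups}, J. Topol. 7 (2014).

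\bibitem[Ke2]{ke2} A. Keating, \emph{Lagrangian tori in four-dimensional Milnor
fibres}, Geom. Funct. Anal. 25 (2015).

\bibitem[KY]{ky} S. Koenig, D. Yang, \emph{Silting objects, simple-minded
collections, $t$-structures and co-$t$-structures for finite-dimensional
algebras}, Doc. Math. 19 (2014).

\bibitem[Lo]{lo} E. Looijenga, \emph{The complement of the bifurcation variety of
a simple singularity}, Invent. Math. 23 (1974).

\bibitem[Ma]{ma} E. Macr\`i, \emph{Stability conditions on curves}, Math. Res.
Lett. 14 (2007).

\bibitem[MMS]{mms} E. Macr\`i, S. Mehrotra, P. Stellari, \emph{Inducing stability
conditions}, J. Algebraic Geom. 18 (2009).

\bibitem[Ok]{oka} K. Oka, \emph{Sur les fonctions analytiques de plusieurs
variables IX}, Japan. J. Math. 23 (1953).

\bibitem[Ol]{ol} F. W. J. Olver, \emph{Asymptotics and special functions},
Academic Press, 1974.

\bibitem[Op]{oai} OpenAI, \emph{A Gepner stability condition on every smooth
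quintic threefold}, preprint (2026), github.com/openai/math.

\bibitem[Po]{po} A. Polishchuk, \emph{Constant families of $t$-structures on
derived categories of coherent sheaves}, Mosc. Math. J. 7 (2007).

\bibitem[QW]{qw} Y. Qiu, J. Woolf, \emph{Contractible stability spaces and
faithful braid group actions}, Geom. Topol. 22 (2018).

\bibitem[Sa]{sa} K. Saito, \emph{Period mapping associated to a primitive form},
Publ. RIMS 19 (1983).

\bibitem[Se1]{se1} P. Seidel, \emph{More about vanishing cycles and mutation}, in:
Symplectic geometry and mirror symmetry, World Scientific, 2001.

\bibitem[Se2]{se2} P. Seidel, \emph{Fukaya categories and Picard--Lefschetz
theory}, European Mathematical Society, 2008.

\bibitem[Ta]{ta} A. Takahashi, \emph{Matrix factorizations and representations of
quivers I}, arXiv:math/0506347.

\bibitem[To]{to} Y. Toda, \emph{Gepner type stability conditions on graded matrix
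factorizations}, Algebr. Geom. 1 (2014).

\end{thebibliography}

\end{document}
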